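\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem*{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\cC}{\mathcal C}
\newcommand{\tC}{\widetilde{\mathcal C}}
\newcommand{\tT}{\widetilde T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\hmu}{\widehat\mu}
\DeclareMathOperator{\Spec}{Spec}
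\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Degenerations of torsors for reductive groups]{Normal crossings degenerations of torsors\\ for arbitrary reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the stack of $G$-torsors over the moduli of stable pointed curves, for every reductive group $G$, connected or not, and in every characteristic prime to the number of components of $G$. This restriction on the characteristic is necessary. The stack is regular, its boundary has normal crossings, and its semistable objects have projective moduli spaces. The result covers twisted parahoric torsors, for which the components of the closed fibre are indexed by twisted affine Dynkin diagrams. For a simply connected almost simple complex group and an irreducible one-nodal curve of genus at least four, the limiting moduli space is a semi-log canonical Fano variety.
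\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a reductive group, and let a smooth projective curve degenerate to a stable curve. A $G$-torsor on the smooth curve need not have a $G$-torsor as its limit. One wants to enlarge $\Bun_G$ so that limits exist, the total space stays regular, and the semistable objects have a projective moduli space. The main theorem of Balaji \cite{Ba} treats an almost simple, simply connected complex group of rank $\ell$, and a family over $\CC[[t]]$ whose closed fibre is irreducible with one node. It gives a regular flat stack whose closed fibre has normal crossings and $\ell+1$ smooth components, together with a proper flat coarse space.

We treat all reductive groups and all stable pointed curves, in positive and mixed characteristic as well. Allowing $G$ to be disconnected brings in non-constant group schemes. If a finite group $\Gamma$ acts on $G^0$ and $P$ is a ramified $\Gamma$-cover of the curve, then the $G^0\rtimes\Gamma$-torsors lifting $P$ are the equivariant $G^0$-torsors on $P$. These are torsors under twisted parahoric group schemes \cite{BS,DH,PR}.

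Let $\Lambda$ be a field or an excellent principal ideal domain. Let $G$ be a smooth affine $\Lambda$-group such that $G^0$ is split reductive and $\Gamma=G/G^0$ is a finite constant group \emph{of order invertible in $\Lambda$}. For connected $G$ one may take $\Lambda=\ZZ$.

Let $S$ be a regular algebraic stack of finite type over $\Lambda$. Let $\cC\to S$ be a twisted stable $n$-pointed curve of genus $g$ \cite{AOV}, with stabilizer $\mu_N$ at every node and marking. A node $e$ has the local form $[\{uv=s_e\}/\mu_N]$. We call the family \emph{transversal of index $N$} if, at each geometric point of a smooth chart of $S$, the $s_e$ are part of a regular system of parameters. The main example is the universal curve over the stack of $N$-th roots of the boundary branches of $\overline{\mathcal M}_{g,n}$. Write $S^\circ$ for the locus of smooth curves.

\begin{main}
There is an integer $N_0$, depending only on $G$, with the following property. For every transversal family $\cC\to S$ of index divisible by $N_0$ there is an algebraic stack $\fX_G$, locally of finite type over $S$, such that:
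\begin{enumerate}
\item Over $S^\circ$ it is the stack of $G$-torsors on $\cC$. Locally it is smooth over an $S$-scheme with equations
\[ s_e=\prod_{j\in J_e}z_j, \]
the sets $J_e$ being disjoint. Thus $\fX_G$ is regular, it is flat over $S$ with reduced fibres, and its boundary has normal crossings. Over a trait, every torsor on a smooth generic fibre has a limit in $\fX_G$ after a finite base change.

\item Every connected component $\fM$ of $\fX_G$ has an open substack $\fM^{ss}$ which over $S^\circ$ consists exactly of the semistable torsors, and which has a normal adequate moduli space $M$, projective over $S$. If $S$ is a Dedekind scheme or a root stack over one, $M$ is flat over $S$. If $\Lambda\supset\QQ$, then for any $S$ the space $M$ is flat, its formation commutes with base change, and its fibres are reduced and Cohen--Macaulay.

\item Let $G^0$ be almost simple and simply connected, of type $X_\ell$. In a geometric fibre of $\fX_G$, fix the induced $\Gamma$-torsor $P$ and the local types at the markings. Let $r_e$ be the order in $\mathrm{Out}(G^0)$ of the monodromy of $P$ at the node $e$, and $I_e$ the set of vertices of the affine Dynkin diagram $X_\ell^{(r_e)}$. Then the irreducible components are smooth and are indexed by $\prod_eI_e$. The closed strata are smooth and irreducible, and are indexed by the tuples of non-empty subsets $J_e\subset I_e$.

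\item Let $G$ be connected, almost simple and simply connected over $\CC$, and let $n=0$ and $g\ge4$. Let $S$ be a smooth curve, with a single singular fibre $\cC_o$ which is irreducible. Then $-K_{M/S}$ is $\QQ$-Cartier and relatively ample, and $M_o$ is a semi-log canonical Fano variety with exactly $\ell+1$ components. Any $j$ of them meet in an irreducible normal variety of codimension $j-1$.
\end{enumerate}
\end{main}

If the characteristic divides $|\Gamma|$, then (2) already fails for smooth curves (Proposition \ref{wild}). When $G^0$ is almost simple, the construction uses no faithful representation, and semistability on nodal curves is a condition on the adjoint bundle and its dual (Proposition \ref{numerical}).

One can descend from the root stack $S$ to $\overline{\mathcal M}_{g,n}$, or to $\CC[[t]]$ in the setting of \cite{Ba}. The stack $\fX_G$ is unchanged, its equations become $t_e=(\prod z_j)^N$, and $M$ is replaced by its relative coarse space. Since the root stack is tame, this preserves projectivity and flatness.

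In positive or mixed characteristic we do not prove that $M$ is flat over bases of higher dimension. We also make no comparison between $\fX_G$ and the stack of \cite{Ba}, whose results are not used.

\subsubsection*{The basic idea in outline}
For each factorization $s=\prod z_j$ we replace the node $uv=s$ by the product of the nodes $u_jv_j=z_j$, divided by a diagonalizable group. The result is an Artin stack of dimension one. Unlike a chain of rational curves, it involves no ordering of the factors, so monodromy causes no difficulty. Torsors on it are unobstructed, and near the new node they are classified by a homomorphism into $G$. We admit the homomorphisms that come from simplices in the space of conjugacy classes. This is Part I.

The direct image of an associated vector bundle is a torsion-free sheaf with tensors. In Part II we show that, over any normal base, such a sheaf comes near a node from a diagonalizable subgroup of $G$. We then construct a projective quotient for these sheaves. In Part III we deduce that $\fX_G$ is projective over their stack, up to finite stabilizers, and obtain $M$ by relative invariant theory.

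\subsubsection*{Related works}
For vector bundles, normal crossings degenerations are due to Gieseker, Nagaraj--Seshadri and Kausz \cite{Gi,NS,Ka}, and over $\overline{\mathcal M}_g$ to Schmitt \cite{Sc1}. Faltings \cite{Fa2} treated orthogonal and symplectic groups; the use of a cyclic cover of the node goes back to him and to Seshadri. Solis \cite{So} obtained a complete normal crossings stack for simple, simply connected complex groups and one node. We take from him and from Martens--Thaddeus \cite{MT} the idea of selecting torsors by the cones of a fan. The group schemes of \cite{Ba} are developed further in \cite{BP}.

Conformal blocks give flat projective families over $\overline{\mathcal M}_g$ in types $A$ and $C$ \cite{BG,MY,Wi}; see also \cite{ZZ}. In characteristic zero, limits of maps to quotient stacks are constructed in \cite{DI}, and moduli for disconnected groups on a fixed smooth curve in \cite{ORT}. For connected groups on smooth curves in positive characteristic see \cite{GLSS,He}. The geometry of the degeneration for vector bundles is studied in \cite{Da}.

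The description of torsors by tensors in \S\ref{git} follows Schmitt \cite{Sc2}; see also \cite{GLSS,MS}. So does the exclusion of degenerate tensors by an optimal flag, which rests on ideas of Kempf and of Ramanan--Ramanathan \cite{RR}. We optimize only over flags defined over the function field, and this avoids any restriction on the characteristic.

\subsubsection*{Notations and Conventions}
\begin{enumerate}
\item[(a)] $X$ is the coarse curve of $\cC$. The curve $C$ keeps the stack structure at the markings only, so its nodes are $xy=t$ with $x=u^N$, $y=v^N$, $t=s^N$. The complement of the nodes is $C^{sm}$. All constructions commute with smooth base change on $S$, so in proofs $S$ is an affine scheme.
\item[(b)] $k$ is an algebraically closed field over $\Lambda$. A \emph{trait} is the spectrum of a complete discrete valuation ring $R$ with algebraically closed residue field, mapping to $S$ with generic point in $S^\circ$. Its fraction field is $K$ and its uniformizer is $\pi$.
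\item[(c)] $\fg=\Lie G$, $\fg_{ad}=\Lie G^0_{ad}$ and $\hmu=\varprojlim\mu_d$. For a torus $T$ we have $\Hom(\hmu,T)=X_*(T)\otimes\QQ/\ZZ$.
\item[(d)] A torsor $E$ on a smooth twisted curve is \emph{semistable} if, for each parabolic subgroup of the group scheme $\Aut(E)^0$, the dominant characters trivial on the centre give line bundles of degree $\le0$. This is Ramanathan's condition.
\item[(e)] For a diagonalizable group $D$ and a smooth affine group $H$, the scheme $\Hom(D,H)$ is smooth, and so are centralizers and transporters \cite[XI]{SGA}. Centralizers of such homomorphisms in $G$ have reductive identity component \cite[A.8.12]{CGP}.
\item[(f)] For a closed embedding $G\subset\GL_r$ the quotient is affine \cite[\S9]{Al}. Hence $G$-torsors on a regular surface extend uniquely across closed points. We call this \emph{purity}.
\item[(g)] Over a $C_1$ field, connected reductive groups are quasi-split and their torsors are trivial \cite[8.6]{BoS}.
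\end{enumerate}

\begin{center}\sc Part I\end{center}

\section{Preliminaries}

Fix a representation $V=V_1\oplus V_1^*$ of $G$ on a free $\Lambda$-module as follows.

\emph{Case I: $G^0$ is not almost simple.} Let $V_1$ be the sum of $\fg_{ad}$ and a faithful representation, and put $Z=1$.

\emph{Case II: $G^0$ is almost simple.} Let $V_1=\fg_{ad}\oplus\Lambda[\Gamma]$, and let $Z$ be the centre of $G^0$.

In both cases $\bar G=G/Z$ is a closed subgroup of $\mathrm{SL}(V)$.

\begin{lem}\label{regular}
Let $\rho:\hmu\to G_k$ be a homomorphism and $T$ a maximal torus of $Z_G(\rho)$. Then $\tT=Z_{G^0}(T)$ is a maximal torus of $G^0$. The action of $\rho$ on $\tT$ is generated by an automorphism $\gamma$ which preserves a basis of the roots, with $\gamma^{|\Gamma|}=1$ and $X_*(T)=X_*(\tT)^\gamma$. Some $\gamma$-invariant element of $\Lie\tT_{ad}$ is annihilated by no root.
\end{lem}

\begin{proof}
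Let $\rho$ factor through $\mu_{d'}\times\mu_q$, with $\mu_{d'}$ \'etale and $\mu_q$ connected. Suppose that $L=Z_{G^0}(T)$ is not a torus. By \cite[7.5]{St1}, $\mu_{d'}$ preserves a Borel pair of $L$, so it fixes the sum of the positive coroots. Thus $H=(L^{\mu_{d'}})^0$ has rank greater than $\dim T$. The group $\rho(\mu_q)$ is central in the connected reductive group $Z_H(\mu_q)^0$, so it lies in a torus, hence in a maximal torus of $H$. That torus centralizes $\rho$, a contradiction.

So $\tT$ is a torus, and it contains the image of $\rho^{|\Gamma|}$. A general cocharacter of $T$ is regular and defines an invariant basis. The formula for $X_*(T)$ follows from maximality. Finally, the simple restricted roots are coordinates on $(\Lie\tT_{ad})^\gamma$. In the lattice they span, a restricted root is primitive or twice a primitive vector, and the latter occurs only if $\gamma$ has even order \cite[\S1]{St1}. Hence no root vanishes identically on this space.
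\end{proof}

\subsubsection*{Apartments}
The \emph{apartment} of $(\rho,T)$ is $\cA=X_*(T)\otimes\RR$. A rational point $\nu$ gives the homomorphism $\rho_\nu=\rho\cdot\nu$. A torus that contains $T$ and centralizes $\rho_\nu$ lies in $\tT^\gamma$. So $T$ is maximal in $Z_G(\rho_\nu)$, and the apartment of $(\rho_\nu,T)$ is $\cA$ with a new origin.

A character of $\hmu\times T$ is an affine function $\cA\to\RR/\ZZ$. The zero sets of the non-constant weights of $V$ are unions of hyperplanes, the \emph{walls}. They divide $\cA$ into bounded, relatively open polytopes, the \emph{cells}. In Case I, a \emph{simplex} means a closed simplex of the barycentric subdivision. In Case II it means the closure of a cell; the walls are then those of an irreducible affine root system (see \S\ref{fibre}).

\begin{lem}\label{bounded}
Over all $k$ and all apartments, there are finitely many cells up to affine isomorphism. There is an $N_0$ such that $\rho_\nu$ factors through $\mu_{N_0}$ for every vertex $\nu$ of a simplex.
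\end{lem}

\begin{proof}
Put $e=|\Gamma|$. Then $\rho^e$ lands in $\tT^\gamma$, and applying $1+\gamma+\dots+\gamma^{e-1}$ shows that $\rho^{e^2}$ lands in $T$. As $\gamma$ permutes the weights of $\tT$ on $V$, there are finitely many possibilities for $X^*(T)$ with its set of weights. Suppose that the origin is a cell. The weights of $T$ on $V^\rho$ then span a subgroup of finite, hence bounded, index, and they kill $\rho^{e^2}$. So $\rho$ has bounded order. This leaves finitely many possible arrangements, each periodic under $X_*(T)$.
\end{proof}

In Case I choose integers $0=\epsilon_0\ll\epsilon_1\ll\cdots$. Let $\psi$ be the function which is affine on simplices and equals $\epsilon_i$ at the barycentre of each $i$-dimensional cell. The barycentric subdivision is a sequence of stellar subdivisions in decreasing order of dimension. By Lemma \ref{bounded} we may therefore assume that $\psi$ is concave on each closed cell, with the maximal simplices as its domains of linearity. In Case II put $\psi=0$.

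\subsubsection*{Admissible homomorphisms}
Let $N_0$ divide $N$. For a non-empty finite set $J$ put
\[ D_J=\{\lambda\in\Gm^J:(\textstyle\prod\lambda_j)^N=1\},\qquad D_J^\circ=\{\lambda:\textstyle\prod\lambda_j=1\}. \]
Then $X^*(D_J)=\ZZ^J/\ZZ(N,\dots,N)$. Consider a simplex with vertices $(\nu_j)_{j\in J}$. A character $\chi$ of the image of $\hmu\times T$ in $G$ lifts to an affine function $\tilde\chi:\cA\to\RR$. The rule $\chi\mapsto(N\tilde\chi(\nu_j))_j$ defines a homomorphism $\phi:D_J\to G_k$. We call the homomorphisms so obtained \emph{admissible}. Restriction to $D_{J'}$, for $J'\subset J$, corresponds to passing to a face.

For positive integers $\mathbf n=(n_j)$ and $d=N\sum n_j$, define $\iota_{\mathbf n}:\mu_d\to D_J$ by $\zeta\mapsto(\zeta^{n_j})$. Then $\phi\iota_{\mathbf n}=\rho_\nu$, where $\nu=\sum n_j\nu_j/\sum n_j$.

\begin{lem}\label{simplex}
Every $\rho:\hmu\to G_k$ equals $\phi\iota_{\mathbf n}$ for an admissible $\phi$. The homomorphism $\phi$ and the ratios of the $n_j$ are unique up to renaming $J$. No non-trivial permutation of $J$ preserves $\phi$.
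\end{lem}

\begin{proof}
Such an expression amounts to a choice of $T$, together with the simplex that has the origin in its relative interior. The roots of $Z_G(\rho)^0$ define walls through the origin, so they vanish on this simplex. Its vertices are therefore central rational cocharacters of $Z_G(\rho)^0$. By conjugacy of maximal tori they do not depend on $T$. Finally, $\phi|D_J^\circ$ determines the differences $\nu_i-\nu_j$. A permutation preserving $\phi$ thus acts on the vertices by a translation, which must be zero.
\end{proof}

\begin{lem}\label{family}
Let $\phi:D_J\to G_A$ be a homomorphism over a strictly henselian local ring. If it is admissible at one geometric point, it is admissible at all of them, with the same values $\psi(\nu_j)$.
\end{lem}

\begin{proof}
Choose a split maximal torus $T$ of $Z_G(\phi)^0$, and let $\rho$ be the restriction of $\phi$ to one coordinate subgroup $\mu_N$. Then $T$ contains $\phi(D_J^\circ)$, so it is fibrewise maximal in $Z_G(\rho)$. Admissibility and the values of $\psi$ depend only on the map $D_J^\circ\to T$ and on the weights of $\mu_N\times T$ on $V$. These are constant.
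\end{proof}

\section{The stack of admissible torsors}

\subsubsection*{Expansions}
Work locally on $S$, and choose a non-empty finite set $J_e$ for each node. The stack
\[ \Big[\Spec\cO_S[z_j]\big/\big(\textstyle\prod_{j\in J_e}z_j-s_e\big)_e\ \Big/\ \textstyle\prod_eD^\circ_{J_e}\Big] \]
is \'etale over Olsson's stack $\mathrm{Log}_S$ of logarithmic structures under the boundary structure of $S$ \cite[\S5]{Ol}. Let $\fE$ be the union of the images. It is a regular quasi-separated algebraic stack, equal to $S^\circ$ over $S^\circ$. A point over a trait is a factorization of each $s_e$ into non-units, up to units. An isomorphism is a bijection of the factors that preserves their valuations.

Over such a chart we replace the node $e$, with $J=J_e$, by
\begin{equation}\label{node}
\big[\Spec\cO[u_j,v_j]/(u_jv_j-z_j)_{j\in J}\ \big/\ D_J\big].
\end{equation}
Here $\lambda$ multiplies $u_j$ by $\lambda_j$ and $v_j$ by $\lambda_j^{-1}$. The map to $\cC$ is $u=\prod u_j$, $v=\prod v_j$, and it is an isomorphism away from the node. The ring in \eqref{node} is free over $\cO$ on the monomials
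\[ m_{\mathbf a}=\prod u_j^{\max(a_j,0)}v_j^{\max(-a_j,0)},\qquad \mathbf a\in\ZZ^J, \]
and its ring of invariants is $\cO[x,y]/(xy-t)$.

These local models glue canonically. Indeed, \eqref{node} is Olsson's \'etale chart of $\mathrm{Log}_{\cC_\fE}$ for the map of monoids
\[ \langle u,v,z_j\mid u+v=\textstyle\sum z_j\rangle\longrightarrow\langle u_j,v_j\rangle. \]
In a quotient of the target by a face one has $u_j=\min(u,z_j)$ and $v_j=\min(v,z_j)$. So the chart is a monomorphism, hence an open immersion. Its image is unaffected by rescaling coordinates, exchanging the branches, permuting $J$, or dropping an invertible $z_j$. We obtain a flat family $\tC\to\fE$ with affine diagonal and good moduli space $X_\fE$.

\subsubsection*{Torsors near a node}
Let $A$ be a complete noetherian local ring with residue field $k$, and let $t\in\mathfrak m_A$. Put
\[ O=A[[x,y]]/(xy-t),\qquad U=U_A=\Spec O\smallsetminus\{x=y=0\}. \]
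A finite $O$-module, or a sheaf on a family of curves, is \emph{relatively torsion-free} if it is flat over the base with torsion-free fibres. This property is stable under base change. If $t$ is not a zero divisor, then $x+y,\,xy$ is a regular sequence on such a module. The module is then recovered as its sections over $U$.

Suppose that $t=(\prod z_j)^N$ with $z_j\in\mathfrak m_A$. Let $B=\bigoplus_\chi B_\chi$ be the base change to $O$ of the ring in \eqref{node}, graded by $X^*(D_J)$. Put $\fn=(\mathfrak m_A,u_j,v_j)$. We normalize induced torsors so that the character $\chi$ gives the line bundle whose module of sections is $B_\chi$.

\begin{lem}\label{rigid}
Let $H$ be a smooth affine $A$-group. An $H$-torsor on $[\Spec B/D_J]$ is induced by a homomorphism $\phi:D_J\to H$. It is determined up to isomorphism by the conjugacy class of $\phi_k$, its \emph{type}.
\end{lem}

\begin{proof}
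Restriction to the closed point gives $\phi_k$; let $\phi$ be any lift to $A$. The isomorphisms between the given torsor and the induced one form the spectrum of a smooth graded $B$-algebra, with a graded point over $B/\fn$. Since $D_J$ is linearly reductive, this point lifts successively to graded points over $B/\fn^i$. Each $B_\chi$ is a finite $O$-module on which the $\fn^i$ induce the adic topology. So the lifts converge to a graded point over $B$.
\end{proof}

The proof applies for any value of $N$, and also to the formal neighbourhood of a marking.

\begin{lem}\label{tf}
If $\phi$ is admissible and $\chi$ is a weight of $D_J$ on $V$ or on $\fg^*$, then $B_\chi$ is relatively torsion-free.
\end{lem}

\begin{proof}
The non-constant weights of $\fg^*$ occur in $V$, and no wall cuts a simplex. Hence $\chi$ has a representative $\mathbf c\in[0,N]^J$. A topological basis of $B_\chi$ is formed by the $m^{(i)}=m_{\mathbf c+i(N,\dots,N)}$, $i\in\ZZ$. We have $xm^{(i)}=m^{(i+1)}$ for $i\ge0$, and $ym^{(i)}=m^{(i-1)}$ for $i<0$. So no non-zero element of a fibre is killed by both $x$ and $y$.
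\end{proof}

\begin{defn}
$\fX_G$ is the stack of pairs consisting of a point of $\fE$ and a $G$-torsor on $\tC$ whose type at each node of each geometric fibre is admissible.
\end{defn}

\begin{thm}\label{stack}
The stack $\fX_G$ is algebraic and quasi-separated, has affine stabilizers, and is smooth over $\fE$. For the universal torsor $E$, the direct image of $E(V)$ on $C$ is relatively torsion-free.
\end{thm}

\begin{proof}
We use the following case of the mapping stack theorem of \cite{HLP}. If a flat, finitely presented stack with affine diagonal has a proper good moduli space over an excellent base, then its stack of maps to $BG$ is algebraic and locally of finite presentation, with quasi-affine diagonal. This applies to $\tC$ over a chart of $\fE$. Obstructions lie in $H^2(\tC_k,E(\fg))$, which vanishes because direct image to the curve $X_k$ is exact.

It remains to see that admissibility is open. On a stratum of $\fE$ it is locally constant by Lemma \ref{family}, so the admissible locus is constructible. Over a complete local ring the torsor is induced near each node by some $\phi$, by Lemma \ref{rigid}. The types at the generizations are restrictions of $\phi$ to subgroups $D_{J'}$, and these are admissible if $\phi_k$ is. The last assertion follows from Lemma \ref{tf}.
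\end{proof}

Each branch $z_j=0$ of the boundary carries the integer $\psi(\nu_j)$. We thus have a line bundle on $\fX_G$,
\begin{equation}\label{L}
\mathcal L=\cO\big(-\textstyle\sum_j\psi(\nu_j)\,\mathrm{div}(z_j)\big).
\end{equation}

\section{Limits over a trait}

\begin{lem}\label{model}
Let $E$ be a $G$-torsor on $C_K$. After a finite extension of $K$, it extends to $C_R^{sm}$. One may prescribe the extension of the induced $\bar G$-torsor, and the extension of $E$ is then unique.
\end{lem}

\begin{proof}
(For the first assertion in characteristic zero, compare \cite{DI}.) By purity it suffices to extend $E$ over the henselization $R_\eta$ of $C_R$ at each generic point $\eta$ of the closed fibre. Let $K_\eta$ be its fraction field and $\kappa$ its residue field.

By Abhyankar's lemma we may assume that $E/G^0$ extends. The group $G(k)$ has a finite subgroup that maps onto $\Gamma$ \cite{Br}, and the Galois group of the $C_1$ field $\kappa$ is projective. So the $\Gamma$-torsor lifts to a $G$-torsor over $\kappa$, and then to a $G$-torsor $E_0$ over $R_\eta$. Put $\cG=\Aut(E_0)^0$. The torsors $E$ and $E_0$ differ by a $\cG$-torsor, which becomes trivial over the $C_1$ field $K_\eta\otimes_K\bar K$. This proves the first assertion.

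Torsors under $\bar\cG$ over $R_\eta$ are trivial. So a prescribed extension for $\bar G$ is the translate of $E_0/Z$ by an element of $\bar\cG(K_\eta)/\bar\cG(R_\eta)$. As $\cG$ is quasi-split, the Iwasawa decomposition gives a representative $u\lambda(\pi)$, with $u$ in the unipotent radical of a Borel subgroup and $\lambda$ a cocharacter. The element $u$ lifts to $\cG$, and so does $\lambda(\pi)$ after we adjoin a root of $\pi$. Uniqueness holds because $G\to\bar G$ is finite and $C_R^{sm}$ is normal.
\end{proof}

At a node we may assume that $t=\pi^d$. Then $U_R$ is the complement of the closed point in
\[ \mathbb D=\big[\Spec R[[\xi_1,\xi_2]]/(\xi_1\xi_2-\pi)\,\big/\,\mu_d\big],\qquad x=\xi_1^d,\quad y=\xi_2^d. \]
By purity a $G$-torsor on $U_R$ extends uniquely to $\mathbb D$. By Lemma \ref{rigid} it is classified by its type $\rho:\hmu\to G_k$.

\begin{prop}\label{trait}
{\rm(a)} Every $G$-torsor on $C_R^{sm}$ comes from a point of $\fX_G(R)$, after a finite extension of $R$.

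{\rm(b)} Given two points of $\fX_G(R)$, every isomorphism between their restrictions to $C_R^{sm}$ extends uniquely to an isomorphism of the points.
\end{prop}

\begin{proof}
By formal gluing we may work at one completed node. For a factorization $z_j=\pi^{n_j}$, the formulas $u_j=\xi_1^{n_j}$, $v_j=\xi_2^{n_j}$ and the homomorphism $\iota_{\mathbf n}$ define a map $\iota:\mathbb D\to[\Spec B/D_J]$ which is the identity on $U_R$.

(a) Write the type as $\phi\iota_{\mathbf n}$, by Lemma \ref{simplex}. After adjoining a root of $\pi$ and rescaling $\mathbf n$, we have $N\sum n_j=d$. The torsor induced by a lift of $\phi$ pulls back under $\iota$ to a torsor of the right type. So it extends the given one.

(b) Let the points have data $(J,\mathbf n,\phi)$ and $(J',\mathbf n',\phi')$. The isomorphism extends over $\mathbb D$, where it is an equivariant $G$-valued function $\sigma$. Its value $\sigma_0\in G(k)$ at the closed point conjugates $\phi\iota_{\mathbf n}$ to $\phi'\iota_{\mathbf n'}$. By Lemma \ref{simplex} there is a unique bijection $J\simeq J'$ under which $\sigma_0$ conjugates $\phi$ to $\phi'$, and it takes $\mathbf n$ to $\mathbf n'$. Any extension must use this bijection, so uniqueness follows from flatness over $R$.

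For existence, lift $\sigma_0$ to the transporter over $R$. We may then assume that $\phi=\phi'$ and $\sigma_0=1$. Choose formal coordinates $f_i\in R[G]$ along the identity which are eigenvectors of $D_J$; their weights $\chi_i$ are those of $\fg^*$. Each $f_i(\sigma)$ is a section over $U_R$ of the line bundle of $\chi_i$, so it lies in $B_{\chi_i}$ by Lemma \ref{tf}. It lies in $\fn$: this is automatic if $\chi_i\ne0$, and follows from $\sigma_0=1$ otherwise. These elements define a graded homomorphism from $R[G]$ to the $\fn$-adic completion of $B$. It lands in $B$, because each $B_\chi$ is complete. This is an automorphism of the torsor whose pull-back under $\iota$ is $\sigma$.
\end{proof}

Theorem \ref{stack}, Lemma \ref{model} and Proposition \ref{trait} prove part (1) of the main theorem.

\section{The closed fibre of the stack and examples}\label{fibre}

Let $G^0$ be almost simple, and fix $\bar\rho:\hmu\to\Gamma$. By Lemma \ref{regular}, every lift of $\bar\rho$ to $G_k$ is $G^0$-conjugate to one that normalizes a fixed Borel pair. The automorphism $\gamma$ and the torus $T$ then depend only on $\bar\rho$. Since $\tT=T\cdot(1-\gamma)\tT$, all the lifts are conjugate into a single apartment. We may choose its origin to act on $G^0$ by pinned automorphisms; let $r$ be the order of $\gamma$.

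The walls are now those of the affine root system $X_\ell^{(r)}$. Two rational points that are $G^0$-conjugate are conjugate under the normalizer of $T$. So the conjugacy classes are the orbits of $W^\gamma\ltimes\mathrm{pr}\,X_*(\tT)$, where $W$ is the Weyl group and $\mathrm{pr}$ is the projection to the $\gamma$-invariants. For simply connected $G^0$ this is the affine Weyl group. These are computations in the pinned root datum; see \cite[Chapter 8]{Kac} and \cite[\S3]{Re}. Thus, for simply connected $G^0$, the $G^0$-classes of admissible homomorphisms over $\bar\rho$ correspond to the faces of an alcove.

\begin{proof}[Proof of part (3)]
The torsor $E/G^0$ descends to $\cC_k$, because $D_J^\circ$ is connected. Choosing an isomorphism of it with $P$ is an \'etale base change, and the types at the markings are locally constant. Order the two branches at each node. By the above, the factors $z_j$ of $s_e$ carry distinct labels in $I_e$. So the locus where the $z_j$ with labels in given sets $J_e$ vanish is globally defined, and it is smooth by Theorem \ref{stack}. We must show that its dense open stratum is non-empty and connected.

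As in Lemma \ref{model}, $P$ lifts to a $G$-torsor at the generic points. Over the $C_1$ field $k((x))$ any two lifts are isomorphic. So we can glue in the prescribed local torsors, and the stratum is non-empty.

Two torsors $E,E'$ in the stratum are isomorphic, compatibly with $P$, at the generic points and on all formal neighbourhoods. Hence $E'$ is obtained from $E$ by regluing along finitely many punctured branches, using elements of $\Aut(E)^0(k((x)))$. This group is generated by the unipotent radicals of two opposite Borel subgroups, since $\Aut(E)^0$ is quasi-split and simply connected \cite[\S11]{St2}. These radicals are affine spaces, so each gluing element is joined to $1$ by a map from $\mathbb A^1$. Regluing along these maps connects $E$ to $E'$.
\end{proof}

With one node and $\Gamma=1$ there are $\ell+1$ components, as in \cite{Ba}. For $\mathrm{SL}_{2l+1}\rtimes\ZZ/2$ and a double cover ramified at the node, the diagram is $A_{2l}^{(2)}$ and there are $l+1$. For $\mathrm{Spin}_8\rtimes\ZZ/3$ with triality at the node there are three.

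\begin{prop}\label{wild}
Let $G$ be a reductive group over $k$, where $p=\mathrm{char}\,k$ divides $|G/G^0|$, and let $g\ge2$. There are a smooth curve of genus $g$ over a trait, and a semistable $G$-torsor on its generic fibre, which does not extend after any base change.
\end{prop}

\begin{proof}
Take a family whose generic fibre is ordinary and whose closed fibre is not. Some $\ZZ/p$-torsor on the geometric generic fibre does not extend. By Jordan decomposition there is an element of order $p^a$ in $G(k)$ whose image in $G/G^0$ has order $p$. The torsor lifts to $\ZZ/p^a$, since $H^2_{\text{\'et}}(C_{\bar K},\ZZ/p)=0$. The induced $G$-torsor is semistable, as a finite cover trivializes it. An extension of it would extend the original \'etale cover.
\end{proof}

Adequate moduli maps are universally closed, so in this situation no proper moduli space exists.

\begin{center}\sc Part II\end{center}

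\section{Torsors on a punctured node over a normal base}\label{punctured}

Let $A$ be a complete normal local domain with residue field $k$, and let $0\ne t\in\mathfrak m_A$. An \emph{arc} is a local homomorphism $\alpha:A\to R$ to a complete discrete valuation ring with residue field $k$, such that $\alpha(t)\ne0$.

An element $a/t^i$ that is integral on all arcs lies in $A$. Otherwise it has a pole, so $t^i/a$ vanishes at some closed point of the blow-up of $(a,t^i)$. A curve through that point, not contained in $t=0$, gives an arc on which $a/t^i$ is not integral.

\begin{lem}\label{covers}
A section of a finite \'etale cover of $U$ over the branch $\Spec k((x))$ extends uniquely to $U$.
\end{lem}

\begin{proof}
Suppose first that $A=R$. The punctured spectrum of $R[[\xi_1,\xi_2]]/(\xi_1\xi_2-\pi)$ is simply connected, and the inverse image of the branch in it is connected. So the section extends there, is invariant, and descends.

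In general, the section lifts to the $\mathfrak m_A$-adic completion of $A((x))$, which is a complete local ring. Inside it, $O$ consists of the series $\sum c_ix^i$ with $c_{-i}\in t^iA$ for all $i>0$. The pull-back of a function on the cover satisfies these conditions on every arc, by the first case. So it lies in $O$. As the cover is quasi-affine, this gives the section. It is unique because $U$ is connected.
\end{proof}

For $\beta\in A[1/t]^*$, let $L_\beta$ be the line bundle on $U$ whose sections are the pairs $(a,b)$ of functions on $\{x\ne0\}$ and $\{y\neq0\}$ with $b=\beta a$. For an arc $\alpha$ put $\nu(\alpha)=\val_\alpha\beta/\val_\alpha t$.

\begin{lem}\label{lines}
{\rm(a)} Every line bundle on $U$ is isomorphic to some $L_\beta$.

{\rm(b)} If $H^0(U,L_\beta)$ is relatively torsion-free, then $\lfloor\nu(\alpha)\rfloor$ and $\lceil\nu(\alpha)\rceil$ do not depend on $\alpha$.
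\end{lem}

\begin{proof}
(a) As $U$ is quasi-affine, there is a section that vanishes at neither point of the closed fibre. Let $\Delta$ be its divisor. The closure of $\Delta$ is finite over $A$, say of generic degree $i$. Let $p_1,p_2$ be the characteristic polynomials of $x,y$ on its generic fibre. Their non-leading coefficients lie in $\mathfrak m_A$, since $A$ is normal. The norms of $x$ and $y$ have product $t^i$, so they are units of $A[1/t]$, and
\[ y^ip_1(x)=\pm\mathrm{Nm}(x)\,p_2(y). \]
Hence $p_1(x)$ on $\{x\ne0\}$ and $p_2(y)$ on $\{y\ne0\}$ define a Cartier divisor $\Delta'$ whose line bundle has the form $L_\beta$. Since the $p_j$ are monic, $\Delta'$ contains no component of $\{t=0\}$. So it is supported on $p_1=p_2=0$, which is finite over $A$. By dimension, all components of $\Delta$ and $\Delta'$ dominate $\Spec A$. On the generic fibre $\Delta\subset\Delta'$, and both have length $i$. Thus $\Delta=\Delta'$.

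(b) The module commutes with base change to arcs. Its images in $k((x))$ and $k((y))$ can therefore be computed on any arc. There they are $x^{\lceil-\nu(\alpha)\rceil}k[[x]]$ and $y^{\lceil\nu(\alpha)\rceil}k[[y]]$.
\end{proof}

If $t^{1/d}\in A$, then $\xi_1\xi_2=t^{1/d}$ defines a $\mu_d$-torsor on $U$. A homomorphism $\rho:\mu_d\to G_A$ then induces a torsor $E_\rho$. For a split torus $T$ centralizing $\rho$ and $\beta\in T(A[1/t])$, write $E_\rho\cdot L_\beta$ for the torsor induced from $\mu_d\times T$. Now $\nu(\alpha)$ is a point of $X_*(T)\otimes\QQ$. Note that $E_{\rho_\nu}=E_\rho\cdot L_{t^\nu}$ whenever $t^\nu$ is defined over $A$.

\begin{thm}\label{cartan}
Let $E$ be a $G$-torsor on $U$ such that $H^0(U,E(V))$ is relatively torsion-free. After replacing $A$ by its normalization in a finite field extension, we have
\[ E\simeq E_\rho\cdot L_\beta, \]
where $T$ is a maximal torus of $Z_G(\rho)^0$ and $\beta\in T(A[1/t])$. All the points $\nu(\alpha)$ lie in a single cell.
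\end{thm}

\begin{proof}
Fix an arc $\alpha_0:A\to R$, and let $\rho:\mu_d\to G_A$ lift the type of $E_R$. Enlarge $A$ and $R$ so that $t^{1/d}\in A$. Choose $T$ over $A$, let $\tT$ and $\gamma$ be as in Lemma \ref{regular}, and put $\cN=N_G(\tT)$. We have $E_R\simeq(E_\rho)_R$.

\emph{Reduction to $\cN$.} Lemma \ref{regular} gives an invariant $h_0\in\Lie\tT_{ad}$ on which all roots are units. It is a section of $E_R(\fg_{ad})$. The module $H^0(U,E(\fg_{ad}))$ commutes with base change to $R$, so it contains an element $h$ that agrees with $h_0$ on the closed fibre. The discriminant of $h$ lies in $O$ and is a non-zero constant on the closed fibre. So it is a unit. The non-vanishing locus of the discriminant in $\fg_{ad}$ is $G\times^{\cN}(\Lie\tT_{ad})^{reg}$. Hence $h$ gives a reduction $E_\cN$ of $E$.

Over $R$ this reduction extends to $\mathbb D$ and has type $\rho$. By Lemma \ref{rigid} it is isomorphic there to $E_\rho$ as an $\cN$-torsor. By Lemma \ref{covers}, the resulting isomorphism of $\cN/\tT$-torsors comes from one over $U$. So $E_\cN$ is the twist of $E_\rho$ by a torsor $\mathcal P$ under $E_\rho(\tT)$ which is trivial on $U_R$.

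\emph{Reduction to $T$.} Let $r$ be the order of $\gamma$, which is invertible in $A$. Let $O'$ and $U'$ be the analogues of $O$ and $U$ for $t^{1/r}$. Then $\mathcal P$ is a $\mu_r$-equivariant $\tT$-torsor on $U'$. By Lemma \ref{lines}(a) its underlying torsor is $L_\beta$, with $\beta\in\tT(A[1/t])$. As it is trivial over $R$, we may multiply $\beta$ by a cocharacter evaluated at $t^{1/r}$ and assume that $\val_{\alpha_0}\beta=0$.

By equivariance $L_{\gamma(\beta)/\beta}$ is trivial. By Lemma \ref{lines}(b), $\gamma(\beta)/\beta$ has valuation zero on every arc, so it lies in $\tT(A)$. The group $A[1/t]^*/A^*$ is torsion-free and $X_*(\tT)^\gamma=X_*(T)$. We may therefore take $\beta\in T(A[1/t])$. Now $L_\beta$ is a $T$-torsor on $U$, and $\mathcal P$ differs from it by a class in
\[ H^1(\mu_r,\tT(O'))=H^1(\mu_r,\tT(k)). \]
This class vanishes over $R$, so it vanishes.

Finally, $E(V)$ is a sum of line bundles $L_{t^c\chi(\beta)}$, where $c+\chi$ runs through affine lifts of the weights of $V$. By Lemma \ref{lines}(b), all the $\nu(\alpha)$ have the same position relative to every wall.
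\end{proof}

\section{Semistability via GIT}\label{git}

Fix a connected component $\fM$ of $\fX_G$. The monodromy group $\Gamma'$ of $E/G^0$ is constant on $\fM$ up to conjugacy. Let $G'\subset G$ be its inverse image. In Case I, $\fM$ is the quotient of a component of $\fX_{G'}$, formed with the same $V$, by a subgroup of $N_\Gamma(\Gamma')/\Gamma'$. This finite group acts on all the stacks and quotients constructed below. So \emph{in Case I we may assume that $\Gamma'=\Gamma$}.

\subsubsection*{The parameter scheme}
Let $\cO(1)$ be the cube of the log canonical bundle of $X$, which is relatively very ample. Let $h$ be its degree, and $h_c$ its degree on a component $c$ of a fibre.

Decompose $V=\bigoplus V_a$ under the maximal central torus of $G$, and put $r_a=\rk V_a$. Let $\Sigma\subset C$ be the sum of the marking gerbes. For a sheaf $F=\bigoplus F_a$ on $C$ and $b=(a,i)$ with $0\le i<N$, let $F_b$ be the direct image of $F_a(-i\Sigma)$ on $X$. A torsion-free $F_a$ amounts to the sheaf $F_{a,0}$ together with the flags at the markings defined by the $F_{a,i}$.

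For the direct image of $E(V)$, the integers $\chi_b=\chi(F_b)$ are constant on $\fM$. We consider only sheaves with these invariants and with rank $r_a$ on every component. For a large integer $m$ put
\[ P_b=\chi_b+r_ahm,\qquad H_b=\Lambda^{P_b},\qquad \bH=\prod\GL(H_b),\qquad c_b=c_a=\frac{Nr_a}{\sum_iP_{a,i}}. \]
Then $mhc_b=1+O(1/m)$. All implied constants are independent of $m$, of the geometric point and of the sheaf. A \emph{framing} of $F$ consists of isomorphisms $H_b\otimes\cO\simeq H^0(F_b(m))$, where we require that $H^1(F_b(m-1))=0$.

Let $\mathbf G=\prod\GL(V_a)$. The ring of $\bar G$-invariant polynomials on $\bigoplus V_a^{\oplus r_a}$ is finitely generated \cite{Se}. Choose homogeneous generators $f$, of degrees $k_f>0$, among them $\delta=\prod\det_{V_a}$. Inverting $\delta$ gives the coordinate ring of $\bar G\backslash\mathbf G$. So a $\bar G$-torsor is the same as a graded vector bundle $F$ with a tuple of polynomial maps
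\[ \tau_f:\bigoplus F_a^{\oplus r_a}\longrightarrow\cO \]
which is locally isomorphic to $(V,(f))$. Where $\tau_\delta$ is invertible, this is a closed condition on $\tau$. For a coherent sheaf, a polynomial map of degree $k_f$ means a linear form on the $k_f$-th divided power.

Framed relatively torsion-free sheaves are parametrized by a scheme built from Quot schemes, flag bundles and frame bundles. The tuples $\tau$ form an affine scheme of finite type over it. The torsors on smooth curves form a locally closed subscheme $Q^\circ$, smooth over $S^\circ$. In the normalization of its closure, let $Q$ be the open set where $\tau_\delta$ is non-zero at each generic point of the fibre. It is separated and of finite type over $S$.

\begin{lem}\label{Q}
Let $Y$ be a normal noetherian $S$-scheme whose generic points lie over $S^\circ$. Then $Q(Y)$ is the set of classes of $\bar G$-torsors $E$ on $C_Y^{sm}$ for which the direct image of $E(V)$ on $C_Y$ is relatively torsion-free, together with a framing.
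\end{lem}

\begin{proof}
On $C_Q^{sm}$ the divisor of $\tau_\delta$ lies over $Q\smallsetminus Q^\circ$ and contains no component of a fibre. So it is empty, and by density $\tau$ defines a torsor. Conversely, the tensors of a torsor on $C_Y^{sm}$ extend across the nodes by normality. The resulting map from $Y$ sends the generic points to $Q^\circ$, so it lifts to the normalization.
\end{proof}

Let $\bT$ be the vector bundle over $S$ of tuples of polynomial maps of degrees $k_f$
\[ \bigoplus_a\Big(\bigoplus_iH_{a,i}\Big)^{\oplus r_a}\longrightarrow H^0(X,\cO(k_fm)). \]
Evaluating $\tau$ on sections gives an equivariant map $\tau_H:Q\to\bT$. It has finite fibres. Indeed, the component $\delta$ determines the kernel of $\bigoplus_iH_{a,i}\otimes\cO\to F_a(m)$ at each generic point. This determines the globally generated torsion-free sheaves $F_b(m)$ with their inclusions, and then $\tau$.

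\subsubsection*{Filtrations}
A \emph{filtration} $w$ of a graded vector space is a decreasing filtration by graded subspaces. We describe it by a homogeneous basis with weights $w_j$, and put $\tr w=\sum w_j$ and $|w|=\max|w_j|$. It is \emph{compatible} with a tuple of polynomials if no monomial of positive weight occurs in them.

Linearize $\bT$ by a multiple of the character $\prod\det_{H_b}^{c_b}$. By the Hilbert--Mumford criterion \cite{Ki}, a geometric point is semistable if and only if
\begin{equation}\label{HM}
\sum_bc_b\tr(w|H_b)\le0\quad\text{for all compatible }w.
\end{equation}
The only invariant functions on $\bT$ come from $S$. So $\bT^{ss}$ has a quotient that is projective over $S$ \cite{Se}. Let $Q^{ss}$ be the inverse image of $\bT^{ss}$.

Consider $(F,\tau)$ on a geometric fibre, and a tuple $w=(w_c)$ of compatible filtrations at the generic points. Let $F_b^{\ge l}$ be the subsheaf of sections of weight $\ge l$ at all these points. The induced filtration on sections is compatible with $\tau_H$. We shall use three facts.

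\smallskip
\emph{(F1) Cones.} Fix bases at the generic points and a total order on their union. The compatible weights that are non-increasing in this order form a rational polyhedral cone. Only finitely many cones occur, so they are generated by integral vectors of size $O(1)$.

\smallskip
\emph{(F2) Traces.} If $\tau$ defines a torsor $E$ at a generic point, then $\tr w_c\le0$, because $\tau_\delta\ne0$. Suppose that $w_c$ is integral and $\tr w_c=0$. Then $\tau$ is regular and $\tau_\delta$ is invertible on the Rees module, which gives a $\Gm$-equivariant $\bar G$-torsor on $\mathbb A^1$. By the argument of Lemma \ref{rigid}, this torsor is pulled back from the origin. So $w_c$ is induced by a cocharacter of $\Aut(E)$. Conversely, such filtrations are compatible and have trace zero. We call $w$ a \emph{$G$-filtration} if each $w_c$ is induced by a rational cocharacter.

\smallskip
\emph{(F3) Slopes.} Filter a vector bundle on a smooth curve of genus $\le g$ by successively choosing line subbundles $L_1,L_2,\dots$ of maximal degree in the quotients. Riemann--Roch in rank two gives $\deg L_{j+1}\le\deg L_j+2g$. So the weights $e_j=\min_{i\le j}\deg L_i$ satisfy
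\[ \deg L_j-O(1)\le e_j\le\deg L_j. \]
We call this the \emph{slope filtration}. It is compatible with every regular polynomial map to $\cO$, because the part of positive weight in a divided power is an extension of line bundles of positive degree. Apply this to the pull-back $F_{a,c}$ of $F_{a,0}$ to the normalization of the component $c$, modulo torsion. Since $\chi_{a,0}$ is fixed, the weights $e=(e_{a,c,j})$ satisfy $\sum_{c,j}e_{a,c,j}=O(1)$ for each $a$.

\begin{thm}\label{finite}
For large $m$, the map $Q^{ss}\to\bT^{ss}$ is finite.
\end{thm}

\begin{proof}
Take a trait and a point of $Q^\circ(K)$ whose image extends to $\bT^{ss}(R)$. We must extend the point to $Q(R)$. By Lemma \ref{model} we may assume that the torsor has some extension to $C_R^{sm}$.

\emph{Step 1: the limit sheaf.} At each generic point $\eta_c$ of the closed fibre, the $H_{a,i}\otimes R$ together generate a lattice in the generic fibre of $F_a(m)$, and $\tau$ is integral on these lattices. They define reflexive extensions $F_b$ on the normal surface $X_R$. The closed fibres $\bar F_b$ are torsion-free and carry regular tensors $\bar\tau$.

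We have $H_b\otimes R\subset H^0(F_b(m))$, and $\tau_H$ is integral on the larger lattices. Some semi-invariant is a unit on $\tau_H$, and enlarging the lattices strictly would give it negative valuation. So the inclusions are equalities. Hence $H_b\otimes k\subset H^0(\bar F_b(m))$, and $\bar F_{a,0}(m)$ is generically generated by sections. In particular, the slope weights satisfy $e_{a,c,j}\ge-mh_c-O(1)$.

\emph{Step 2: $|e|=O(\sqrt m)$.} Use the compatible filtration $w_{a,c,j}=e_{a,c,j}/h_c$. The sheaf $\bar F_b/\bar F_b^{\ge l}$ embeds in the sum of the corresponding quotients of the $\bar F_{a,c}$. By the lower bound on $e$,
\[ h^0\big((\bar F_b/\bar F_b^{\ge l})(m)\big)\le\sum_{w_{a,c,j}<l}(e_{a,c,j}+mh_c)+O(1). \]
Also $P_b=\sum_{c,j}(e_{a,c,j}+mh_c)+O(1)$. Subtracting bounds $\dim H_b^{\ge l}$ from below. Integration over $-|w|\le l\le|w|$ then gives
\[ \tr(w|H_b)\ \ge\ \sum_{c,j}w_{a,c,j}(e_{a,c,j}+mh_c)-O(|e|)\ \ge\ \frac1h\sum_{c,j}e_{a,c,j}^2-O(m+|e|). \]
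By \eqref{HM}, $|e|^2=O(m+|e|)$, as claimed.

The sheaf $\bar F_b$ contains, with finite colength, the direct image of bounded twists of the $\bar F_{a,c}$. So $H^1(\bar F_b(m-1))=0$ for large $m$, and $H_b\otimes k=H^0(\bar F_b(m))$.

\emph{Step 3: $\bar\tau_\delta\ne0$ at each $\eta_c$.} Suppose that it vanishes at $\eta_c$. Compare our lattice with the one given by an extension of the torsor. For a suitable basis $(v_j)$ of the first, the second has basis $(\pi^{-w_j}v_j)$. On the second, $\tau$ is integral and $\tau_\delta$ is a unit. So the $w_j$ define a filtration over the residue field of $\eta_c$ which is compatible with $\bar\tau$ and has positive trace.

Among all compatible filtrations over this field, choose $w$ minimizing $\sum(w_j-1)^2$. By (F1) it exists and its weights belong to a fixed finite list. By the previous paragraph $\tr w>0$.

The tensors $\bar\tau$ induce regular tensors $\gr\bar\tau$ on the bundle $\bigoplus_{a,l}\gr^l\bar F_{a,c}$. Let $e'$ be the slope filtration of these summands. It is compatible with $\gr\bar\tau$, so in a lifted basis $w+\varepsilon e'$ is compatible with $\bar\tau$ for small $\varepsilon>0$. Minimality gives $\sum(w_j-1)e_j'\ge0$. Therefore
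\[ \sum_{a,l}l\deg\gr^l\bar F_{a,c}\ \ge\ \sum_a\deg\bar F_{a,c}-O(1)\ \ge\ -O(\sqrt m). \]
By Step 2, every subbundle of $\bar F_{a,c}$ has degree at most $O(\sqrt m)$. Summation by parts now shows that each $\bar F_{a,c}^{\ge l}$ has degree at least $-O(\sqrt m)$.

Extend $w$ by zero on the other components. Since $h^0\ge\chi$, we obtain
\[ mh\sum_bc_b\tr(w|H_b)\ \ge\ Nmh_c\tr w-O(\sqrt m). \]
For large $m$ this contradicts \eqref{HM}.

Thus our lattices extend the torsor over each $\eta_c$, and by purity over $C_R^{sm}$. Step 2 and Lemma \ref{Q} give the point of $Q(R)$.
\end{proof}

\subsubsection*{The numerical criterion}
For a geometric point $E$ of $\fM$, with direct image $F$, and a $G$-filtration $w$, put
\[ \mu(w)=\sum_bc_b\sum_ll\,\chi(\gr^lF_b(m)). \]

\begin{prop}\label{numerical}
Let $m$ be large. Then $E$ has a framing that defines a point of $Q^{ss}$ if and only if $\mu(w)\le0$ for all $G$-filtrations. If the inequality is strict for all $w\ne0$, then $\tau_H$ is stable. On a smooth curve, the condition $\mu\le0$ is semistability.
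\end{prop}

In Case II there is only one $a$, so the condition reads $\sum_{b,l}l\,\chi(\gr^lF_b)\le0$ and does not involve $m$.

\begin{proof}
Let $t_b(w)$ be the trace of the filtration $H^0(F_b^{\ge l}(m))$, and put $t(w)=\sum c_bt_b(w)$. If $F$ has a framing, then $\mu(w)\le t(w)$, because $\chi\le h^0$. This proves necessity.

Conversely, suppose that $\mu\le0$. The slope filtration $e$ has total trace $O(1)$. Write it as a non-negative combination of the generators in (F1). By (F2), the generators that are not $G$-filtrations have total trace $\le-1$, so their coefficients are $O(1)$. Thus $e=w+O(1)$, where $w$ is a $G$-filtration adapted to the same flags. Then
\[ 0\ \ge\ mh\,\mu(w)\ \ge\ \tfrac12|e|^2-O(1+|e|), \]
so $|e|=O(1)$. In particular, $F$ has a framing.

Take a filtration of the $H_b$ compatible with $\tau_H$. Its images span a compatible filtration $w$ at the generic points, and its trace on $H_b$ is at most $t_b(w)$. The function $t$ is linear on each cone of (F1), so it suffices to consider a generator $w$.

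Since $|e|=O(1)$, every subsheaf $F'\subset F_b$ satisfies
\[ h^0(F'(m))\le m\sum_ch_c\rk_cF'+O(1). \]
If $H^1(F'(m))\ne0$, the bound improves by $m$: apply it to the kernel of a non-zero map $F'(m)\to\omega_X$. Hence
\[ mh\,t(w)\le Nm\sum_ch_c\tr w_c+O(1), \]
with an improvement by $m$ if some $H^1(F_b^{\ge l}(m))$ is non-zero. So $t(w)<0$ unless $w$ is a $G$-filtration and all these groups vanish. In that case $t(w)=\mu(w)\le0$. If the inequalities are strict, equality in \eqref{HM} forces $w=0$. All weights on the $H_b$ are then $\le0$, hence zero.

On a smooth curve, Riemann--Roch on $C$ and the equality $\tr w=0$ give
\[ \mu(w)=N\sum_ac_a\sum_ll\Big(\deg\gr^lF_a-\frac{\rk\gr^lF_a}{r_a}\deg F_a\Big). \]
Let $w$ come from the cocharacter $\lambda$. The right side is the degree of a rational character of the parabolic subgroup defined by $\lambda$. This character vanishes on the central torus of $G$. It is defined over the function field, and $\Gamma'=\Gamma$ in Case I, so it vanishes on the connected centre of $\Aut(E)^0$. On the derived group it is dual to $\lambda$ under the positive definite invariant form $N\sum c_a\tr_{V_a}$. So it is dominant, and all dominant characters trivial on the centre arise in this way.
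\end{proof}

\begin{center}\sc Part III\end{center}

\section{The moduli construction}

\begin{lem}\label{proper}
Let $W\to Y$ be a morphism of algebraic stacks, locally of finite type and with finite diagonal. Assume that $Y$ is noetherian, that $W$ has finitely many irreducible components, and that the fibres are quasi-compact. Assume also the existence part of the valuative criterion, for discrete valuation rings whose generic point maps to a generic point of $W$. Then $W\to Y$ is proper.
\end{lem}

\begin{proof}
We may take $Y$ affine and replace $W$ by its coarse space. For $y\in Y$, choose a quasi-compact dense open $W_0\subset W$ containing the fibre over $y$. Choose a compactification of $W_0$ over $Y$ in which $W_0$ is dense. By the valuative hypothesis it has no boundary point over $y$. So over a neighbourhood of $y$ the space $W_0$ is proper. There it is closed and dense in $W$, hence equal to $W$.
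\end{proof}

Let $W$ be the stack of framed objects of $\fM$. It is an $\bH$-torsor over an open substack of $\fM$, so it is regular, and irreducible if non-empty. Theorem \ref{stack} and Lemma \ref{Q} give an equivariant morphism $W\to Q$.

\begin{thm}\label{projective}
The morphism $W\to Q$ is proper with finite diagonal. A power of the line bundle \eqref{L} descends to the coarse space of $W$ and is ample relative to $Q$.
\end{thm}

\begin{proof}
The part of $W$ over $S^\circ$ is dense, so separatedness can be tested on traits. It follows from Proposition \ref{trait}(b) and the uniqueness in Lemma \ref{model}. The stabilizers are affine, so the diagonal is finite. The existence part of the valuative criterion on traits follows from Lemma \ref{model} and Proposition \ref{trait}(a).

\emph{Suppose first that $Z=1$.} Then $W\to Q$ is an open and closed immersion over $S^\circ$, and we replace $Q$ by the component that $W$ meets. Fix a point of $Q$. Choose a complete flat local extension of its local ring with algebraically closed residue field. Let $A$ be the normalization of one of its components.

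After a finite extension, Theorem \ref{cartan} gives $\rho$, $T$, $\beta$ and a cell $\sigma$ at each node. A rational affine function $\ell=c+\chi$ on $\sigma$ defines the element $s^c\chi(\beta)^{1/N}$ of $(A[1/t]^*/A^*)\otimes\QQ$. Its valuation on an arc is $\ell(\nu(\alpha))\val_\alpha s$. Choose a lattice of such functions containing the barycentric coordinates of all maximal simplices of $\bar\sigma$. After another finite extension, we get a homomorphism from this lattice to $A[1/t]^*$. Functions that are non-negative on $\sigma$ map into $A$, by the criterion with arcs in \S\ref{punctured}. This is a morphism from $\Spec A$ to the toric variety of the cone over $\bar\sigma$.

The triangulation defines a projective toric modification of this variety. Pull back the modifications for all the nodes, and let $Y'$ be the normalization of the component that dominates $\Spec A$.

Over the chart of a simplex with vertices $\nu_j$, the barycentric coordinates give regular functions $z_j$. We may assume that $\prod z_j=s$. Consider the torsor on \eqref{node} induced by the admissible homomorphism of this simplex. Splitting $D_J$ as $\mu_N\times D_J^\circ$ at a vertex $\nu_0$, we find that its restriction to the punctured node is
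\[ E_{\rho_{\nu_0}}\cdot L_{\beta'},\qquad \beta'=\prod_jz_j^{N(\nu_j-\nu_0)}. \]
The elements $\beta'$ and $\beta t^{-\nu_0}$ have the same valuation on every arc, so they differ by a unit of $A$. The restriction is therefore $E_\rho\cdot L_\beta$. By formal gluing we get local lifts of $Y'\to Q$ to $W$. They glue, since $Y'$ is normal and the diagonal is finite. The pull-back of $\mathcal L$ to $Y'$ is the toric line bundle of the functions $\psi$, which is ample over $A$ by their concavity.

As the component varies, the closed fibres of the finitely many $Y'$ cover the geometric fibre of $W$. Indeed, by flatness each point of that fibre is the specialization of a generic point along a trait. After an extension the trait lifts to some $Y'$, and the two resulting maps to $W$ agree by separatedness.

So the fibres of $W$ are quasi-compact, and $W\to Q$ is proper by Lemma \ref{proper}. As the inertia is finite, a power of $\mathcal L$ descends to the coarse space. Each fibre of that space is covered by a projective scheme on which $\mathcal L$ is ample. The covering contracts no curve, so it is finite, and $\mathcal L$ is ample on the fibre.

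\emph{Now let $Z\ne1$}, so that $\mathcal L$ is trivial. Let $\bar W$ be the corresponding stack for $\bar G$. By the first case it is proper and quasi-finite over $Q$. By Lemma \ref{proper} it suffices to show that $W\to\bar W$ has finite fibres.

The classes of lifts of a $\bar G$-torsor on $\tC_k$ form at most one orbit of $H^1(\tC_k,Z')$, where $Z'$ is the twist of $Z$ by the $\Gamma$-cover $P$. By the Hochschild--Serre and Kummer sequences, this group is finite provided that $\mathrm{Pic}(P)$ has finite $i$-torsion for all $i$. Now a line bundle on $P$ descends to the good moduli space, a nodal curve, as soon as the stabilizers of the closed points act trivially on it. Only finitely many of these stabilizers are non-trivial, and their character groups are finitely generated. The Picard group of a nodal curve has finite $i$-torsion. This completes the proof.
\end{proof}

\begin{proof}[Proof of part (2)]
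By Theorem \ref{finite} and \cite{Se}, $Q^{ss}$ has a quotient $M_1$ by $\bH$ which is projective over $S$. The coarse space of $W\times_QQ^{ss}$ is projective over $Q^{ss}$, which is affine over $M_1$. Let $M$ be the relative Proj, over $M_1$, of the algebra of $\bH$-invariant sections of the powers of $\mathcal L$. Let $W^{ss}$ be the locus where some such section of positive degree does not vanish, and put $\fM^{ss}=[W^{ss}/\bH]$.

By \cite{Se,Al}, $M$ is projective over $M_1$ and is an adequate moduli space of $\fM^{ss}$. It is normal because $\fM^{ss}$ is. Over $S^\circ$, and everywhere in Case II, the bundle $\mathcal L$ is trivial. There $W^{ss}$ is the full inverse image of $Q^{ss}$, which Proposition \ref{numerical} describes.

Over a Dedekind scheme, the invariants of a flat algebra are torsion-free, hence flat. The case of a root stack follows by flat base change. If $\Lambda\supset\QQ$, then $M$ is a good moduli space. So it is flat, it commutes with base change, and its fibres are reduced. Its local rings are pure subrings of regular rings, hence Cohen--Macaulay \cite{HH}. By flatness the fibres are Cohen--Macaulay too.
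\end{proof}

\section{The closed fibre of the moduli space}

We adopt the hypotheses of part (4). By transversality, $\cC_o$ has one node. Here $F$ denotes the direct image of $E(\fg)$, so that $\mu(w)$ is a positive multiple of $\sum_ll\,\chi(\gr^lF)$.

\begin{lem}\label{stable}
The generic point of every stratum of the closed fibre of $\fX_G$ is stable. The generic point of every component has the centre of $G$ as its automorphism group.
\end{lem}

\begin{proof}
Let $\cC'$ be the normalization of $\cC_o$. It has genus $g'=g-1\ge3$ and two $\mu_N$-points, whose sum we call $\Sigma'$. Fix $j_0\in J$, and map $\cC'$ to $\tC_k$ as follows. On the first branch put $u_{j_0}=u$, the other $u_j=1$, and all $v_j=0$. On the second branch do the same with $u$ and $v$ exchanged. Let $E'$ be the pull-back of $E$. The basis in Lemma \ref{tf} gives inclusions of direct images on $X_o$,
\begin{equation}\label{sandwich}
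E'(\fg)(-\Sigma')\ \subset\ F\ \subset\ E'(\fg).
\end{equation}
So $H^1(F)\to H^1(E'(\fg))$ is onto, and $E\mapsto E'$ is a smooth morphism. Thus $E'$ is generic when $E$ is. By generic smoothness, every reduction of $E'$ to a subgroup $H\subset G$ satisfies $H^1(E'(\fg/\mathfrak h))=0$. Riemann--Roch then gives
\begin{equation}\label{generic}
\deg E'(\fg/\mathfrak h)\ge(g'-1)\dim\fg/\mathfrak h.
\end{equation}

Since $\mu$ is linear on Weyl chambers, it suffices to test the filtration of a fundamental coweight. Let $\fg=\bigoplus\fg_l$ be its grading, and put $d_l=\dim\fg_l$. The graded bundles have degrees $-\kappa ld_l$, for some $\kappa\in\QQ$. In the sums below, $l\ge1$. By \eqref{generic}, $\kappa\sum ld_l\ge(g'-1)\sum d_l$. The Cauchy--Schwarz inequality then gives $\kappa\sum l^2d_l\ge(g'-1)\sum ld_l$. From \eqref{sandwich} and Riemann--Roch we get
\[ \sum\big(\chi(F^{\ge l})-\chi(F/F^{>-l})\big)\ \le\ 2\sum l(1-\kappa l)d_l\ \le\ 2(2-g')\sum ld_l\ <\ 0. \]
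The left side is a positive multiple of $\mu(w)$. So $E$ is stable, by Proposition \ref{numerical} and Theorems \ref{finite} and \ref{projective}.

At the generic point of a component we have $|J|=1$, so automorphisms of the object are automorphisms of the torsor. They have finite order. A non-central one would reduce $E'$ to a proper centralizer $H$. Then $\fg/\mathfrak h$ is self-dual, so $E'(\fg/\mathfrak h)$ has degree zero, contrary to \eqref{generic}.
\end{proof}

\begin{proof}[Proof of part (4)]
The image of a closed substack in a good moduli space is its good moduli space, and taking images commutes with intersections. So part (3) and Lemma \ref{stable} give the assertions about the components of $M_o$.

By Lemma \ref{stable} and, for the smooth fibres, \cite[II.6]{Fa1}, the map $\fM^{ss}\to M$ is a gerbe under the centre of $G$ outside a subset of $M$ of codimension at least two. The canonical bundle of $\fM$ over $\fE$ is $\det R\Gamma(F)$. The canonical bundle of $\fE$ over $S$ has a logarithmic generator, unique up to sign. Since $\det F$ is trivial on $C^{sm}$, the polarization of $M$ pulls back to a positive power of $\det R\Gamma(F)^{-1}$, locally on $S$. Hence $-K_{M/S}$ is $\QQ$-Cartier and relatively ample.

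Locally on $M$, trivialize a multiple of $K_M$. The associated cyclic cover of $\fM^{ss}$ is \'etale, because $K_{\fM}$ is a line bundle. Its good moduli space $M'$ is finite over $M$, \'etale in codimension one, and Cohen--Macaulay with trivial canonical class. So $M'_o$ is Gorenstein. Its local rings are pure in those of a normal crossings variety, so it is Du Bois \cite{GM}. A Gorenstein Du Bois variety is semi-log canonical \cite[4.2]{Do}. By inversion of adjunction $(M',M'_o)$ is log canonical, and therefore so is $(M,M_o)$. By adjunction, the Cohen--Macaulay Cartier divisor $M_o$ is semi-log canonical \cite[2.3]{Ko}, and $-K_{M_o}$ is ample.
\end{proof}

\end{document}
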